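\documentclass{amsart}

\usepackage{tikz-cd}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dive}{\operatorname{div}}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\title[Grid-filling graphs]{Grid-filling graphs: embedding polynomial growth in the optimal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 05C12, 51F30; Secondary 05C76, 05D40, 46B85}
\keywords{polynomial growth, intrinsic dimension, graph product structure, H\"older bijection, Feige's problem}

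\begin{document}

\begin{abstract}
We prove that a graph whose balls of radius $r$ have $O(r^\rho)$ vertices embeds in $\ZZ^n$ with bounded edge lengths as soon as $n>\rho$, and that a graph with $N^n$ vertices can be made to fill the cube $\{1,\dots,N\}^n$ exactly. The dimension $\lfloor\rho\rfloor+1$ is optimal for every $\rho\geq1$. This determines the constant in the asymptotic form of Levin's conjecture. In the borderline case $\rho=n$ we obtain a polylogarithmic upper bound in Feige's problem on mapping lattice points onto a grid.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

How many dimensions does it take to wire a network with short wires? Picture the vertices of a graph placed at distinct points of $\ZZ^n$, with the two ends of each edge at most $\lambda$ apart. A ball of radius $r$ in the graph is then trapped in a cube of side $2\lambda r$, so it has $O(r^n)$ vertices. It is tempting to believe the converse: if each ball is small enough to fit, then all of them can be made to fit at once. But a graph with small balls need not look like a lattice. It has no coordinates, it need not be doubling, and it may contain subdivided expanders of every size. Moreover, a choice that spreads out one ball may crowd it against another that is far away in the graph.

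To state the problem, let $c,\rho\geq1$. A metric space has \emph{growth $(c,\rho)$} if each closed ball $B(x,r)$ with $r\geq 1$ has at most $cr^\rho$ points. Graphs carry the path metric, $\RR^n$ carries the $\ell_\infty$ norm, and $[N]:=\{1,\dots,N\}$. Write $P$ for the two-way infinite path, $K_m$ for the complete graph, and $\boxtimes$ for the strong product. A graph is isomorphic to a subgraph of $P^{\boxtimes n}\boxtimes K_m$ exactly when it has a map to $\ZZ^n$ that sends adjacent vertices to points at distance at most $1$ and whose fibers have at most $m$ points. Up to the values of $m$ and $\lambda$, this is the same as a wiring of the kind just described. Let $n^*(\rho)$ be the least $n$ with the following property: for each $c$ there is an $m$ such that $P^{\boxtimes n}\boxtimes K_m$ contains every finite graph of growth $(c,\rho)$.

Counting suggests that $n^*(\rho)$ should be close to $\rho$. It also limits how much a wiring can contract long distances. If $f$ is an injection into $\ZZ^n$ with $\norm{f(x)-f(y)}\leq H\,d(x,y)^\alpha$, then
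\begin{equation}\label{eq:count}
\abs{B(x,r)}\leq(2Hr^\alpha+1)^n .
\end{equation}
So a space whose balls really have about $r^\rho$ points requires $\alpha\geq\rho/n$.

Levin, together with Linial, London, and Rabinovich \cite{LLR}, conjectured that a graph with $\abs{B(x,r)}\leq r^\rho$ for $r\geq2$ is a subgraph of $P^{\boxtimes n}$ with $n=O(\rho)$. Krauthgamer and Lee \cite{KL} refuted this by showing that the right order is $\rho\log\rho$. Bernshteyn and Yu \cite{BY} then established the conjecture in an asymptotic form, in which constants may depend on $c$. Their theorem gives $n^*(\rho)=O(\rho)$, and this is the best earlier bound that we know. A sharp version was proposed by Campbell et al.~\cite{Cam}. They conjectured that for integer $\rho$ it suffices to use a clique and $\rho$ factors, if the factors are allowed to be trees of linear growth. In this note we determine $n^*(\rho)$. We do so by filling cubes at the rate allowed by \eqref{eq:count}, up to a logarithm.

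\begin{theorem}\label{thm:main}
Let $1\leq\rho<n$ and $c\geq1$. There is a constant $C=C(n,\rho,c)$ such that every metric space $X$ with growth $(c,\rho)$ and exactly $N^n$ points admits a bijection $f:X\to[N]^n$ with
\begin{equation}\label{eq:main}
\norm{f(x)-f(y)}\leq C\,t^{\rho/n}(\log t)^{(\rho+4)/n},\quad\text{where }t=2+d(x,y).
\end{equation}
\end{theorem}

\begin{cor}\label{cor:product}
For every $\rho\geq1$ we have $n^*(\rho)=\lfloor\rho\rfloor+1$. Moreover, every connected graph with growth $(c,\rho)$, finite or infinite, is a subgraph of $P^{\boxtimes(\lfloor\rho\rfloor+1)}\boxtimes K_m$ with $m=m(\rho,c)$.
\end{cor}

In particular, graphs of linear growth can be wired in the plane, and graphs of quadratic growth in space. The logarithm in \eqref{eq:main} cannot be removed when $\rho>1$.

The borderline case $\rho=n$ contains a question of Feige \cite{Mat}. Let $\lambda_n(N)$ be the least $\lambda$ such that every set of $N^n$ points of $\ZZ^n$ has a $\lambda$-Lipschitz bijection onto $[N]^n$. Feige asked whether $\lambda_2(N)$ is bounded. Dymond, Kalu\v{z}a, and Kopeck\'a \cite{DKK} proved that $\lambda_n(N)$ is unbounded for each $n\geq2$, which leaves the problem of its rate of growth. Dymond \cite{Dym} obtained a logarithmic bound for random sets, and he notes that no nontrivial bound was known for arbitrary ones. The trivial bound is $\lambda_n(N)\leq N$.

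\begin{theorem}\label{thm:border}
Let $n\geq1$ and $c\geq1$. There is a constant $C=C(n,c)$ such that every metric space $X$ with growth $(c,n)$ and exactly $N^n$ points, $N\geq2$, admits a bijection $f:X\to[N]^n$ with
\begin{equation}\label{eq:border}
\norm{f(x)-f(y)}\leq C\,(\log N)^{2+4/n}\bigl(1+d(x,y)\bigr).
\end{equation}
In particular, $\lambda_n(N)=O\bigl((\log N)^{2+4/n}\bigr)$.
\end{theorem}

Both theorems are proved in Sections~\ref{sec:digits} and~\ref{sec:transform}. In Section~\ref{sec:further} we derive the corollaries, prove the lower bounds, and discuss the powers of the logarithm, which we have not determined.

Our model is the case in which the domain is itself a lattice.

\begin{theorem}[Stong \cite{Stong}]\label{thm:stong}
If $1\leq m\leq n$, then some bijection $\ZZ^m\to\ZZ^n$ is $(m/n)$-H\"older.
\end{theorem}

Badger and Palmer \cite{BP} turned Stong's construction into an $m/(m+1)$-H\"older map of $[0,1]^m$ onto $[0,1]^{m+1}$, which solved a problem of Arnold. Shchepin \cite{Shc} solved it independently. The construction in \cite{BP} rests on a division of labor. Their map is a product of simple maps, followed by a linear map with coefficients $1,2,4,\dots$, followed by a Lipschitz map onto the cube. The factors alone are responsible for the H\"older estimate. The linear map is responsible for filling the cube, and it succeeds because the factors write different binary digits of the same coordinate. Our map has the same shape. Up to a rounding at the end, it is the composition
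\begin{equation}\label{eq:factor}
\begin{tikzcd}[column sep=large]
X \arrow[r, "\otimes_i g_i"]
  & {([0,1]^n)^k} \arrow[r, "L"]
  & \RR^n/N\ZZ^n \arrow[r, "\pi"]
  & {[0,N]^n},
\end{tikzcd}
\end{equation}
where each $g_i$ is Lipschitz with a small constant, $L(w_0,\dots,w_{k-1})=N\sum_i2^{-i}w_i$, and $\pi$ is $4$-Lipschitz. In \cite{BP,Stong} the factors are curves, one for each coordinate of the domain, and an exact condition on their digits makes the linear map bijective on lattice points. Our domain has no coordinates. We use one factor for each scale, and we require that each digit be uniformly distributed. The map $L$ then spreads $X$ evenly on average. The two main steps are Proposition~\ref{prop:digit}, which supplies the factors, and Proposition~\ref{prop:step}, which chooses them so that the deviations from the average are summable.

Several other ingredients are borrowed. Summing random maps over scales and applying the local lemma is the method of \cite{KL,BY}. The exponential shifts in Section~\ref{sec:digits} descend from the graph decompositions of Linial and Saks \cite{LS} and of Miller, Peng, and Xu \cite{MPX}. Correcting a density one scale at a time follows Rivi\`ere and Ye \cite{RY} and Burago and Kleiner \cite{BK}, and each correction is a flow of Moser \cite{Mos}. Polylogarithmic bounds for related layout problems are due to Feige \cite{Fei} and Vempala \cite{Vem}.

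\section{Digit functions with small Lipschitz constant} \label{sec:digits}

Throughout Sections~\ref{sec:digits} and~\ref{sec:transform}, we fix $n\geq1$ and a finite metric space $X$. A digit of our map will be a random function on $X$ that varies slowly, is exactly uniform at each point, and takes independent values at distant points.

\begin{prop}\label{prop:digit}
Let $r>0$, and let $D$ be a positive integer such that every ball of radius $2r$ in $X$ has at most $D$ points. There are independent random vectors $(Y_y)_{y\in X}$ and a random map $g:X\to[0,1]^n$ with the following properties.
\begin{enumerate}
\item[(a)] For each $x$, the point $g(x)$ is uniformly distributed in $[0,1]^n$.
\item[(b)] For each $x$, the point $g(x)$ is a function of $(Y_y)_{y\in B(x,r)}$.
\item[(c)] For every outcome, $g$ is Lipschitz with constant $4\log(D+1)/r$.
\item[(d)] Let $S\subset X$ be nonempty. For $x\in S$, let $\xi_x$ be a real function of $g(x)$ with $\EE\xi_x=0$ and $\abs{\xi_x}\leq b$. Then for all $\theta>0$,
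\[
\PP\Bigl(\Bigl|\sum_{x\in S}\xi_x\Bigr|\geq\theta\Bigr)\leq2\exp\Bigl(-\frac{\theta^2}{2Db^2\abs S}\Bigr).
\]
\end{enumerate}
\end{prop}

We first build one coordinate of $g$. Put $A:=\log(D+1)$. Let the $Y_y$ be independent and take values in $[0,A]$, with distribution function
\[
H(s)=\frac{1-e^{-s}}{1-e^{-A}}\quad\text{for }0\leq s\leq A.
\]
Define
\begin{equation}\label{eq:h}
h(x):=\max_{y\in X}\Bigl(Y_y-\frac Ar\,d(x,y)\Bigr).
\end{equation}
Then $h$ is $(A/r)$-Lipschitz for every outcome. The term $y=x$ in \eqref{eq:h} is nonnegative, and the terms with $d(x,y)>r$ are negative. Hence the maximum may be taken over $B(x,r)$. Let $\Phi_x(s):=\PP(h(x)\leq s)$.

\begin{lemma}\label{lem:cdf}
For each $x\in X$, the function $\Phi_x$ is $2$-Lipschitz on $\RR$.
\end{lemma}

\begin{proof}
By independence, $\Phi_x=\prod_{y\in B(x,r)}H_y$, where $H_y(s):=H(s+A\,d(x,y)/r)$. In particular, $\Phi_x$ is increasing and Lipschitz. On $(0,A)$ we have
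\[
H'=1-H+\frac1{e^A-1}=1-H+\frac1D,
\]
and $H'=0$ outside $[0,A]$. Therefore, almost everywhere,
\[
\Phi_x'=\sum_yH_y'\prod_{y'\neq y}H_{y'}\leq\sum_y(1-H_y)\prod_{y'\neq y}H_{y'}+\frac{\abs{B(x,r)}}{D}.
\]
The last sum is the probability that exactly one of a family of independent events occurs, so it is at most $1$. The last fraction is also at most $1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:digit}]
Put $u(x):=\Phi_x(h(x))$. Since $\Phi_x$ is continuous, $u(x)$ is uniform on $[0,1]$, and it depends only on the $Y_y$ with $y\in B(x,r)$. Let $x,x'\in X$ and $\varepsilon:=A\,d(x,x')/r$. Because $\abs{h(x)-h(x')}\leq\varepsilon$ for every outcome, we have $\Phi_x(s)\leq\Phi_{x'}(s+\varepsilon)$ for all $s$. Lemma~\ref{lem:cdf} now gives
\[
u(x)\leq\Phi_{x'}(h(x)+\varepsilon)\leq\Phi_{x'}(h(x')+2\varepsilon)\leq u(x')+4\varepsilon .
\]
By symmetry, $u$ is $(4A/r)$-Lipschitz. Let the coordinates of $g$ be $n$ independent copies of $u$, and let $Y_y$ now stand for the vector of the $n$ variables attached to $y$. Then (a), (b), and (c) hold.

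For (d) we use an argument of Janson \cite{Jan}. Each point of $S$ is within distance $2r$ of at most $D-1$ others. A greedy coloring therefore splits $S$ into sets $S_1,\dots,S_D$, some possibly empty, in each of which distinct points are more than $2r$ apart. By (b), the variables $\xi_x$ with $x\in S_i$ are independent. H\"older's inequality and Hoeffding's lemma give, for all real $s$,
\[
\EE\exp\Bigl(s\sum_{x\in S}\xi_x\Bigr)\leq\prod_{i=1}^D\Bigl(\EE\exp\Bigl(sD\sum_{x\in S_i}\xi_x\Bigr)\Bigr)^{1/D}\leq\exp\bigl(\tfrac12s^2Db^2\abs S\bigr).
\]
Apply Markov's inequality with $s=\pm\theta/(Db^2\abs S)$.
\end{proof}

\section{The dyadic transformation and the bijection} \label{sec:transform}

In this section $\abs X=N^n$. We work on the torus $\TT:=\RR^n/N\ZZ^n$, with the quotient metric $d_\TT$ and with Lebesgue measure of total mass $N^n$. For a vector, a matrix, or an array of derivatives, $\norm{\cdot}$ denotes the largest absolute value of an entry. For a function on $\TT$, it also includes the supremum over $\TT$. Until Section~\ref{subsec:assemble}, the letter $C$ denotes constants that depend only on $n$.

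\subsection{Dyadic expansions with uniform digits} \label{subsec:dyadic}

Let $W_0,W_1,\dots$ be independent and uniform in $[0,1]^n$. The Fourier transform of the law of $\sum_{i\geq0}2^{-i}W_i$ is an infinite product that decays faster than any power. Hence this law has a $C^\infty$ density $\kappa$, which is supported in $[0,2]^n$. Put $\kappa_R(z):=R^{-n}\kappa(z/R)$. Splitting off the leading digit gives
\begin{equation}\label{eq:refine}
\kappa_R(z)=\int_{[0,1]^n}\kappa_{R/2}(z-Rw)\,dw .
\end{equation}
This identity takes the place of the digit arithmetic in \cite{BP,Stong}. It says that no volume is lost when we pass from one scale to the next.

For a compactly supported function $\varphi$ on $\RR^n$, let $\varphi^\sharp(z):=\sum_{a\in N\ZZ^n}\varphi(z+a)$, regarded as a function on $\TT$. If $\varphi$ is supported in $[0,2R]^n$ with $R\leq N$, then at most $3^n$ terms of this sum are nonzero at any point. Given $F:X\to\TT$ and $0<R\leq N$, define
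\[
p[F,R](z):=\sum_{x\in X}\kappa_R^\sharp\bigl(z-F(x)\bigr).
\]
One should think of $F(x)$ as the sum of the digits of $x$ that have been chosen so far. Then $p[F,R]$ is the expected density of the image of $X$ when the remaining digits are uniform. By \eqref{eq:refine}, the function $\kappa_N^\sharp$ is the average of $\kappa_{N/2}^\sharp$ over $\TT$, which is $N^{-n}$. Hence
\begin{equation}\label{eq:start}
p[0,N]\equiv1 .
\end{equation}

\begin{lemma}\label{lem:count}
Suppose that $p[F,R]\leq2$. For each $z\in\TT$, the set
\[
X_z:=\{x\in X:d_\TT(F(x),z)\leq2R\}
\]
has at most $2(8R)^n$ points.
\end{lemma}

\begin{proof}
For $x\in X_z$, the function $\kappa_R^\sharp(\cdot-F(x))$ has integral $1$ and is supported in the ball of radius $4R$ about $z$. That ball has measure at most $(8R)^n$. Integrate $p[F,R]$ over it.
\end{proof}

\subsection{Choosing one digit} \label{subsec:step}

It will not be enough to keep the density close to $1$. To end with a bijection, we also need to know that the error made at each scale can be repaired locally. We therefore estimate a vector field whose divergence is that error.

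\begin{prop}\label{prop:step}
There are constants $R_*$ and $C_1$, depending only on $n$, with the following property. Let $R_*\leq R\leq N$, and put
\[
\delta:=(\log R)^{-5/4},\qquad D:=\lfloor R^n(\log R)^{-4}\rfloor .
\]
Let $r>0$ be such that every ball of radius $2r$ in $X$ has at most $D$ points. Let $F:X\to\TT$ be such that $p:=p[F,R]\leq2$. Then there are a map $g:X\to[0,1]^n$, Lipschitz with constant $4\log(D+1)/r$, and a smooth vector field $J$ on $\TT$, such that $\tilde p:=p[F+Rg,R/2]$ satisfies
\begin{equation}\label{eq:step}
\tilde p=p-\dive J,\qquad\norm J\leq C_1\delta R,\qquad\norm{\nabla J}\leq C_1\delta,\qquad\norm{\nabla p},\norm{\nabla\tilde p}\leq C_1/R .
\end{equation}
\end{prop}

\begin{proof}
We take $R_*$ so large that $D\geq1$ and $1/R\leq\delta\leq1$. It will be enlarged once more below. Let $g$ be the random map of Proposition~\ref{prop:digit}.

\emph{The vector field.} For $z\in\RR^n$ and $w\in[0,1]^n$, put
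\[
j_0(z,w):=Rw\int_0^1\kappa_{R/2}(z-sRw)\,ds,\qquad j(z,w):=j_0(z,w)-\int_{[0,1]^n}j_0(z,w')\,dw' .
\]
The fundamental theorem of calculus gives $\dive_zj_0(z,w)=\kappa_{R/2}(z)-\kappa_{R/2}(z-Rw)$. Together with \eqref{eq:refine}, this yields
\[
\dive_zj(z,w)=\kappa_R(z)-\kappa_{R/2}(z-Rw).
\]
Define
\begin{equation}\label{eq:J}
J(z):=\sum_{x\in X}j^\sharp\bigl(z-F(x),g(x)\bigr),
\end{equation}
where $\sharp$ acts on the first variable. Then $\dive J=p-\tilde p$ for every outcome.

The function $j(\cdot,w)$ is smooth and supported in $[0,2R]^n$, and $\norm{\nabla_z^lj}\leq CR^{1-n-l}$ for $l=0,1,2$. Hence only the points of $X_z$ contribute to $J$ and its derivatives at $z$. By Lemma~\ref{lem:count}, for every outcome,
\begin{equation}\label{eq:crude}
\norm{\nabla J}\leq C\quad\text{and}\quad\norm{\nabla^2J}\leq C/R .
\end{equation}
In the same way $\norm{\nabla p}\leq C/R$, and then $\norm{\nabla\tilde p}\leq C/R$ by \eqref{eq:crude}. It remains to find an outcome for which $J$ and $\nabla J$ are small.

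\emph{The bad events.} Let $Z\subset\TT$ be a cubical grid whose mesh lies between $\delta R/2$ and $\delta R$. For $z\in Z$, let $A_z$ be the event that some entry of $J(z)/R$ or of $\nabla J(z)$ exceeds $\delta$ in absolute value. By \eqref{eq:J}, each of these $n+n^2$ entries has the form $\sum_{x\in X_z}\xi_x$, where $\xi_x$ is a function of $g(x)$ and $\abs{\xi_x}\leq CR^{-n}$. Also $\EE\xi_x=0$, because $g(x)$ is uniform and $\int j(z,w)\,dw=0$ for all $z$. Proposition~\ref{prop:digit}(d) and Lemma~\ref{lem:count} give
\begin{equation}\label{eq:prob}
\PP(A_z)\leq C\exp\Bigl(-\frac{\delta^2R^n}{CD}\Bigr)\leq C\exp\Bigl(-\frac{(\log R)^{3/2}}{C}\Bigr).
\end{equation}

The event $A_z$ is determined by the variables $Y_y$ with $y\in\bigcup_{x\in X_z}B(x,r)$. If $A_z$ and $A_{z'}$ share one of these variables, then there are $x\in X_z$ and $x'\in X_{z'}$ with $d(x,x')\leq2r$. For given $z$, there are at most $CR^n$ choices of $x$, then at most $D$ choices of $x'$, and then at most $C\delta^{-n}$ choices of $z'$. Thus $A_z$ is mutually independent of all but at most $\Delta:=CR^{3n}$ of the other events.

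The Lov\'asz local lemma \cite[Corollary~5.1.2]{AS} states that in this situation, if $e(\Delta+1)\max_z\PP(A_z)\leq1$, then with positive probability none of the events occurs. By \eqref{eq:prob}, this condition holds once $R_*$ is large. Fix an outcome in which no $A_z$ occurs. Every point of $\TT$ is within $\delta R$ of $Z$, so \eqref{eq:crude} gives $\norm J\leq C\delta R$ and $\norm{\nabla J}\leq C\delta$.
\end{proof}

\begin{lemma}\label{lem:flow}
Suppose that \eqref{eq:step} holds and that $p,\tilde p\geq\frac12$. Then there is a diffeomorphism $\Psi$ of $\TT$ that pushes $\tilde p\,dz$ forward to $p\,dz$ and is Lipschitz with constant $e^{C_2\delta}$, where $C_2=C_2(n)$.
\end{lemma}

\begin{proof}
For $0\leq s\leq1$, put $q_s:=(1-s)\tilde p+sp=\tilde p+s\dive J$ and $v_s:=-J/q_s$. Then $q_s\geq\frac12$ and $\partial_sq_s+\dive(q_sv_s)=0$. Hence the flow of $v_s$ from time $0$ to time $1$ is a diffeomorphism $\Psi$ that pushes $q_0\,dz$ forward to $q_1\,dz$. By \eqref{eq:step},
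\[
\norm{\nabla v_s}\leq2\norm{\nabla J}+4\norm J\,\norm{\nabla q_s}\leq(2C_1+4C_1^2)\delta .
\]
The Lipschitz bound follows from Gr\"onwall's inequality.
\end{proof}

\subsection{Assembling the bijection} \label{subsec:assemble}

Now suppose that $X$ has growth $(c,\rho)$ with $1\leq\rho\leq n$. From here on, $C$ may depend on $n$, $\rho$, and $c$. Choose $S=S(n,c)\geq R_*$ so large that $R^n(\log R)^{-4}\geq c$ for all $R\geq S$, and so that
\begin{equation}\label{eq:S}
\sum_{l\geq0}\bigl(\log(2^lS)\bigr)^{-5/4}\leq\min\Bigl\{\frac1{2nC_1},\frac{\log2}{C_2}\Bigr\}.
\end{equation}
If $N<S$, then every bijection $X\to[N]^n$ satisfies \eqref{eq:main} and \eqref{eq:border} with a suitable $C$. We assume that $N\geq S$. Put $R_i:=2^{-i}N$, and let $k$ be the least index with $R_k<S$.

\begin{lemma}\label{lem:digits}
There are maps $g_0,\dots,g_{k-1}:X\to[0,1]^n$ and a $2$-Lipschitz map $\Theta:\TT\to\TT$ with the following properties. For all $x,y\in X$ and $i<k$,
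\begin{equation}\label{eq:gi}
\norm{g_i(x)-g_i(y)}\leq\min\bigl\{1,\ C\,d(x,y)\,R_i^{-n/\rho}(\log R_i)^{1+4/\rho}\bigr\}.
\end{equation}
If $F:=\sum_{i<k}R_ig_i$ modulo $N\ZZ^n$, then $\Theta$ pushes $p[F,R_k]\,dz$ forward to Lebesgue measure.
\end{lemma}

\begin{proof}
For $i<k$, put $\delta_i:=(\log R_i)^{-5/4}$ and
\[
r_i:=\frac12\Bigl(\frac{R_i^n}{c(\log R_i)^4}\Bigr)^{1/\rho}.
\]
Then $2r_i\geq1$, so a ball of radius $2r_i$ has at most $\lfloor R_i^n(\log R_i)^{-4}\rfloor$ points. Since $R_{k-1-l}\geq2^lS$, the sum $\sum_{i<k}\delta_i$ is at most the left side of \eqref{eq:S}.

Let $F_0:=0$ and $p_0:=p[F_0,R_0]$, which equals $1$ by \eqref{eq:start}. Suppose that $i<k$ and that $F_i$ has been defined so that $p_i:=p[F_i,R_i]$ satisfies
\begin{equation}\label{eq:induct}
\norm{p_i-1}\leq nC_1\sum_{l<i}\delta_l\leq\tfrac12 .
\end{equation}
Apply Proposition~\ref{prop:step} with $F_i$, $R_i$, and $r_i$ to obtain $g_i$, and put $F_{i+1}:=F_i+R_ig_i$. The Lipschitz bound in that proposition gives \eqref{eq:gi}. By \eqref{eq:step} we have $\norm{p_{i+1}-p_i}\leq nC_1\delta_i$, so \eqref{eq:induct} holds for $i+1$. Lemma~\ref{lem:flow} now provides a map $\Psi_i$ that pushes $p_{i+1}\,dz$ forward to $p_i\,dz$.

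Put $\Theta:=\Psi_0\circ\dots\circ\Psi_{k-1}$. It pushes $p_k\,dz$ forward to $p_0\,dz=dz$. Its Lipschitz constant is at most $\exp(C_2\sum_i\delta_i)\leq2$ by \eqref{eq:S}.
\end{proof}

The map $F$ is the composition $L\circ\bigotimes_ig_i$ in \eqref{eq:factor}. To define $\pi$, let $\tau:\TT\to[0,N]^n$ be the fold whose coordinates are $2\dist(z_l,N\ZZ)$, $1\leq l\leq n$. It is $2$-Lipschitz and pushes Lebesgue measure forward to Lebesgue measure. Put $\pi:=\tau\circ\Theta$.

\begin{lemma}\label{lem:round}
There is a bijection $f:X\to[N]^n$ with $\norm{f(x)-\pi(F(x))}\leq8S+1$ for all $x\in X$.
\end{lemma}

\begin{proof}
Let $\mu_x$ be the image under $\pi$ of the probability measure $\kappa_{R_k}^\sharp(z-F(x))\,dz$. Since $\pi$ is $4$-Lipschitz and $R_k<S$, the measure $\mu_x$ is supported within distance $8S$ of $\pi(F(x))$. By Lemma~\ref{lem:digits}, the sum $\sum_x\mu_x$ is Lebesgue measure on $[0,N]^n$. For $a\in[N]^n$, let $Q_a:=a-[0,1]^n$. Then the square matrix $\bigl(\mu_x(Q_a)\bigr)_{x,a}$ is doubly stochastic. By Birkhoff's theorem, there is a bijection $f$ with $\mu_x(Q_{f(x)})>0$ for all $x$. This bijection has the required property.
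\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:border}]
Let $f$ be given by Lemma~\ref{lem:round}. By \eqref{eq:gi},
\begin{equation}\label{eq:sum}
\norm{f(x)-f(y)}\leq16S+2+4\sum_{i<k}\min\bigl\{R_i,\ C\,d(x,y)\,R_i^{1-n/\rho}(\log R_i)^{1+4/\rho}\bigr\}.
\end{equation}
If $\rho=n$, then the sum has at most $C\log N$ terms, each at most $C\,d(x,y)(\log N)^{1+4/n}$. This proves \eqref{eq:border}. A subset of $\ZZ^n$ has growth $(3^n,n)$, and its distinct points are at distance at least $1$. The bound on $\lambda_n(N)$ follows.

Suppose that $\rho<n$. Put $t:=2+d(x,y)$ and $Q:=t^{\rho/n}(\log t)^{(\rho+4)/n}$. The terms of \eqref{eq:sum} with $R_i\leq Q$ add up to at most $2Q$. For each $l\geq0$, at most one $R_i$ lies in $(2^lQ,2^{l+1}Q]$, and it satisfies $\log R_i\leq C(l+1)\log t$. Since $1-n/\rho<0$, the terms with $R_i>Q$ add up to at most
\[
C\,t\,Q^{1-n/\rho}(\log t)^{1+4/\rho}\sum_{l\geq0}2^{l(1-n/\rho)}(l+1)^{1+4/\rho}\leq CQ,
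\]
where we used $Q^{n/\rho}=t(\log t)^{1+4/\rho}$. Finally, $Q$ is bounded below because $t\geq2$, so $16S+2\leq CQ$. This proves \eqref{eq:main}.
\end{proof}

\section{Corollaries and logarithmic factors} \label{sec:further}

\subsection{Lattices and strong products} \label{subsec:products}

\begin{cor}\label{cor:inject}
Let $1\leq\rho<n$ and $c\geq1$. There is an integer $\lambda=\lambda(n,\rho,c)$ such that every finite or connected graph $G$ with growth $(c,\rho)$ has an injection into $\ZZ^n$ that sends adjacent vertices to points at distance at most $\lambda$. If $G$ has at most $N^n$ vertices, then the image can be taken inside $[N]^n$.
\end{cor}

\begin{proof}
Suppose that $G$ has at most $N^n$ vertices. Add isolated vertices until there are exactly $N^n$, and declare vertices in different components to be at distance $N^n$. This defines a metric. A ball of radius less than $N^n$ is a ball of $G$ or a single point, and any other ball has at most as many points as its radius. Hence the space has growth $(c,\rho)$, and Theorem~\ref{thm:main} applies.

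Suppose that $G$ is infinite and connected, and fix a vertex $o$. The subgraph induced on $B(o,l)$ is finite and has growth $(c,\rho)$. Let $f_l$ be an injection of it as above, translated so that $f_l(o)=0$. Then $\norm{f_l(x)}\leq\lambda\,d(o,x)$ whenever $f_l(x)$ is defined. Along a diagonal subsequence, each $f_l(x)$ is eventually constant. The limit is the required injection.
\end{proof}

Thus a single graph of bounded degree with $(1+o(1))M$ vertices contains all graphs that have $M$ vertices and growth $(c,\rho)$. Theorem~\ref{thm:main} also shows that the obstruction found in \cite{DKK} disappears with one extra dimension: if $m<n$, then every set of $N^n$ points of $\ZZ^m$ has a bijection onto $[N]^n$ whose Lipschitz constant depends only on $n$.

For the lower bounds we subdivide expanders. This is a standard device, used for the same purpose in \cite{KL}, and we claim no novelty for the example.

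\begin{prop}\label{prop:lower}
Let $\rho>1$. There is a constant $c_0=c_0(\rho)$ such that for each large even integer $\ell$ there is a connected graph $G_\ell$ with growth $(c_0,\rho)$, with at most $3(\ell\log\ell)^\rho$ vertices, and with the following property. Let $T_1,\dots,T_n$ be trees with growth $(c_1,1)$, and let $\omega\geq1$. Suppose that $\varphi_i:G_\ell\to T_i$ are maps with $d(\varphi_i(x),\varphi_i(y))\leq\omega$ whenever $d(x,y)\leq\ell$. Then some fiber of $(\varphi_1,\dots,\varphi_n)$ has at least $(\ell\log\ell)^\rho/(C\omega^n)$ vertices, where $C=C(n,c_1)$.
\end{prop}

\begin{proof}
Let $M$ be the least even integer with $M\geq\ell^{\rho-1}(\log\ell)^\rho$. By \cite{Bol}, there is an absolute constant $\eta>0$ such that, for large $\ell$, there is a $3$-regular graph $\Gamma$ on $M$ vertices in which every set $U$ of at most $M/2$ vertices is left by at least $\eta\abs U$ edges. Let $G_\ell$ be obtained by replacing each edge of $\Gamma$ with a path of length $\ell$. It has at most $3M\ell/2\leq3(\ell\log\ell)^\rho$ vertices.

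At most $3\cdot2^{\lceil s/\ell\rceil}$ paths of length $s$ start at a given vertex. Hence $\abs{B(x,r)}\leq7r\,2^{r/\ell}$ for $r\geq1$. This is at most $14r$ when $r\leq\ell$, and at most $7r^\rho$ when $\ell\leq r\leq(\rho-1)\ell\log_2\ell$. For larger $r$, the whole graph has at most $3(\rho-1)^{-\rho}r^\rho$ vertices. This proves the growth bound.

Fix $i$. Choose a vertex $o_i$ of $T_i$ such that each component of $T_i-o_i$ contains the images of at most $M/2$ vertices of $\Gamma$. For an edge $e$ of $T_i$, let $U_e$ be the set of vertices of $\Gamma$ whose images are separated from $o_i$ by $e$. Then $\abs{U_e}\leq M/2$. An edge $uv$ of $\Gamma$ leaves $U_e$ exactly when $e$ lies on the path from $\varphi_i(u)$ to $\varphi_i(v)$. Therefore,
\[
\sum_{v\in\Gamma}d(\varphi_i(v),o_i)=\sum_e\abs{U_e}\leq\frac1\eta\sum_{uv\in E(\Gamma)}d(\varphi_i(u),\varphi_i(v))\leq\frac{3M\omega}{2\eta}.
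\]
By Markov's inequality, at least $M/2$ vertices $v$ of $\Gamma$ satisfy $d(\varphi_i(v),o_i)\leq3n\omega/\eta$ for all $i$. For each of them, take the first $\ell/2$ vertices of one of the three paths that start at $v$. These sets are disjoint. So at least $M\ell/4$ vertices are mapped into $\prod_iB(o_i,(3n/\eta+1)\omega)$, which has at most $C\omega^n$ points.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:product}]
Let $n=\lfloor\rho\rfloor+1$, and let $f$ and $\lambda$ be given by Corollary~\ref{cor:inject}. The map $x\mapsto\lfloor f(x)/\lambda\rfloor$, with the floor taken in each coordinate, sends adjacent vertices to points at distance at most $1$. Its fibers have at most $m:=\lambda^n$ points. Hence $G$ is a subgraph of $P^{\boxtimes n}\boxtimes K_m$.

Now let $n\leq\rho$. If $\rho>1$ and $G_\ell$ is a subgraph of $P^{\boxtimes n}\boxtimes K_m$, then Proposition~\ref{prop:lower} with $\omega=\ell$ gives $m\geq(\log\ell)^\rho/C$, which is unbounded. If $\rho=1$, note that a finite subgraph of $P\boxtimes K_m$ has bandwidth less than $2m$. There are finite graphs of uniformly linear growth and arbitrarily large bandwidth; see Chung and Seymour \cite{CS}. In both cases $n^*(\rho)>n$.
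\end{proof}

Proposition~\ref{prop:lower} allows arbitrary trees of linear growth in place of paths. So the conjecture of \cite{Cam} fails as stated for every integer $\rho\geq2$, a consequence that may well be known. Corollary~\ref{cor:product} shows that it becomes true after adding a single factor, and that all of the factors can then be paths.

\subsection{Logarithmic factors} \label{subsec:logs}

One can also keep the conjectured number of factors and enlarge the clique. Apply Theorem~\ref{thm:border} in place of Theorem~\ref{thm:main} in the two arguments above. It follows that a graph with $M\geq2$ vertices and growth $(c,n)$ is a subgraph of $P^{\boxtimes n}\boxtimes K_m$ with $m\leq C(\log M)^{2n+4}$. For $n\geq2$, the graphs $G_\ell$ show that $m\geq(\log M)^n/C$ can be necessary.

Next, let $f$ be any injection of $G_\ell$ into $\ZZ^n$. By Proposition~\ref{prop:lower}, some pair with $d(x,y)\leq\ell$ has
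\[
\norm{f(x)-f(y)}\geq C^{-1}(\ell\log\ell)^{\rho/n}.
\]
Hence for $1<\rho<n$, the best power of $\log t$ in \eqref{eq:main} lies between $\rho/n$ and $(\rho+4)/n$. In particular, the exact exponent of Theorem~\ref{thm:stong} is not available for general graphs. Likewise, for $n\geq2$ the best power of $\log N$ in \eqref{eq:border} lies between $1$ and $2+4/n$. The graphs $G_\ell$ are far from being subsets of a lattice, so they give no lower bound for $\lambda_n(N)$.

\begin{question}\label{q:logs}
Does Theorem~\ref{thm:main} hold with $(t\log t)^{\rho/n}$ on the right side of \eqref{eq:main}? Does Theorem~\ref{thm:border} hold with $\log N$ in place of $(\log N)^{2+4/n}$?
\end{question}

\end{document}
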